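\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.0in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[prop]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\epsilon}
\newcommand{\IP}[1]{\langle #1\rangle}
\renewcommand{\bar}[1]{\overline{#1}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Topology of BHE threefolds]{Torsion and realization in the topology of Bismut-Hermitian-Einstein threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Streets classified compact non-K\"ahler Bismut-Hermitian-Einstein (BHE) threefolds up to finite covers and diffeomorphism, assuming quasiregularity and conditions on the orbifold divisors. We remove these assumptions. His list holds for all structures which are not quasiregular, and otherwise holds exactly when an explicit torsion group vanishes. We show that every manifold on the list is BHE, which answers a question of Grantcharov-Grantcharov-Poon. We also show that the torsion occurs. In particular, we disprove the conjecture that the orbifold divisors are rational, and obtain infinitely many homotopy types of simply connected BHE threefolds with the Betti numbers of $S^3\times S^3$.
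\end{abstract}

\maketitle

\section{Introduction}

A Hermitian manifold is \emph{Bismut-Hermitian-Einstein} (BHE) if it is pluriclosed and its Bismut Ricci form vanishes. A compact non-K\"ahler BHE manifold $M$ is a generalized Ricci soliton and carries canonical commuting Killing fields $V,JV$ \cite{JFS}. It is \emph{quasiregular} if these generate a two-torus. For threefolds the quotient is then a K\"ahler orbifold surface \cite{ABLS}. We will call the following manifolds \emph{standard}, where $r\geq1$:
\[
M_r=\#^{r-1}(S^2\times S^4)\,\#^r(S^3\times S^3),\qquad N_r\times S^1\ \text{ with }\ N_r=\#^r(S^2\times S^3),\qquad S^3\times T^3.
\]
Streets \cite[Theorems 1.3, 1.4]{Streets} showed that a compact non-K\"ahler BHE threefold has a standard finite cover under three hypotheses: it is quasiregular, the orbifold divisors have genus zero, and, in the simply connected case, intersecting divisors have coprime multiplicities. He conjectured that the genus zero hypothesis is automatic. In the other direction, only finitely many standard manifolds were known to be BHE. These are the Bismut-flat $M_1$ and $S^3\times T^3$, the manifold $N_1\times S^1$ \cite{CGMS,ALL} (cf.\ also \cite{PR}), and $N_9\times S^1$ and two further $M_r$ \cite{ALLR}.

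The natural guess is that the standard manifolds are precisely the ones which occur. We prove that they all occur, that others do too, and we identify the obstruction to being standard. We begin with infinite fundamental group. Let $L_m$ be the simply connected spin five-manifold with $H_2=(\Z/m)^2$.

\begin{thm}\label{t:infinite}
Let $M$ be a compact non-K\"ahler BHE threefold with $|\pi_1(M)|=\infty$. Then a finite cover of $M$ is diffeomorphic to $S^3\times T^3$, or to
\[
(N_r\,\#^nL_m)\times S^1,\qquad r\geq1,\quad n\geq0,\quad m\geq2,\quad (m-2)(n-1)\leq3.
\]
If $M$ is not quasiregular then $n=0$.
\end{thm}

\noindent The torsion groups allowed here are those found by Koll\'ar for positive Sasakian five-manifolds \cite{KollarE}. We adapt his minimal model argument, although our quotients are not log del Pezzo surfaces.

For finite fundamental group we pass to the universal cover. In the quasiregular case, let the orbifold divisors $D_i$ have multiplicities $m_i$ and genera $g_i$. Let $\mathcal G$ be the graph with a vertex for each $D_i$, and an edge of weight $\gcd(m_i,m_j)$ for each point of $D_i\cap D_j$. Let $Z(\mathcal G)\subset H_1(\mathcal G;\Q/\Z)$ consist of the cycles whose coefficient on every edge is annihilated by the weight of that edge. For a prime $p$, let $\mathcal G_p$ be the full subgraph on the vertices with $p\mid m_i$.

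\begin{thm}\label{t:finite}
Let $M$ be a compact simply connected non-K\"ahler BHE threefold.
\begin{enumerate}
\item If $M$ is not quasiregular, then $M\cong M_r$ for some $r$.
\item If $M$ is quasiregular, then
\[
\Tor H_2(M)\cong\bigoplus_i(\Z/m_i)^{2g_i}\oplus Z(\mathcal G).
\]
At most one $g_i$ is positive, and $(m_i-2)(g_i-1)\leq3$. Moreover $M\cong M_r$ for some $r$ if and only if every $g_i$ vanishes and every $\mathcal G_p$ is a forest.
\end{enumerate}
\end{thm}

\noindent The formula extends \cite[Proposition 28]{KollarC} and \cite[Proposition 4.12]{Streets} to noncyclic stabilizers, which are responsible for the new term $Z(\mathcal G)$. We next turn to existence.

\begin{thm}\label{t:standard}
Every standard manifold admits a quasiregular non-K\"ahler BHE structure.
\end{thm}

\noindent Thus the classification up to finite covers is exact whenever the universal cover has torsion-free $H_2$. Our last theorem shows that neither the genus hypothesis nor the coprimality hypothesis of \cite{Streets} can simply be dropped.

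\begin{thm}\label{t:torsion}
There are compact quasiregular non-K\"ahler BHE threefolds $M$ of each of the following kinds:
\begin{enumerate}
\item $M\cong(N_9\#L_m)\times S^1$ for every $m\geq2$, and $M\cong(N_1\#^6L_2)\times S^1$.
\item $\pi_1(M)=1$ and $H_2(M)=(\Z/m)^2$ for every odd $m\geq3$, the orbifold locus being one elliptic curve.
\item $\pi_1(M)=1$ and $H_2(M)=\Z^4\oplus\Z/2$, all orbifold divisors being rational.
\end{enumerate}
In particular the genus zero conjecture of \cite{Streets} is false.
\end{thm}

\noindent The examples are obtained by gluing Ricci-flat ALE spaces into explicit orbifolds, in the tradition of \cite{AP,BR}. The closest earlier result is the desingularization theorem of Apostolov-Lahdili-Lee-Rochon \cite{ALLR}, which applies when all singularities are isolated and all are resolved. We need partial resolutions and smoothings, in the presence of orbifold divisors. Both extensions are proposed as future directions in \cite{ALLR}, as is the idea of partially resolving the orbifolds of \cite{ALL}. We give a self-contained proof, which treats the sixth order equation as a triangular system of second order equations.

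\begin{rmk}\
\begin{enumerate}
\item Theorem \ref{t:standard} answers the question of \cite{GGP} whether every $M_r$ admits a pluriclosed metric with vanishing Bismut Ricci form.
\item The analogue of Yau's finiteness conjecture for BHE manifolds with free abelian fundamental group is raised in \cite[Remark 1.5]{Streets}. By Theorem \ref{t:torsion} it fails even for simply connected threefolds with $b_2=0$ and $b_3=2$.
\item We do not determine exactly which triples $(r,m,n)$ with $n>0$ occur in Theorem \ref{t:infinite}. Nor do we classify up to diffeomorphism the manifolds of Theorem \ref{t:finite} which have torsion.
\end{enumerate}
\end{rmk}

\section{Transverse geometry}

Let $M$ be a compact non-K\"ahler BHE threefold, and put $d^c=i(\bar\partial-\partial)$. We recall \cite[Theorem 1.1]{ABLS}, in the form given in \cite[\S2.1]{ALL}. After scaling, $V$ and $JV$ are Bismut-parallel holomorphic Killing fields of unit length. On $\mathcal H=\{V,JV\}^\perp$ there is a transverse K\"ahler form $\omega$, with Ricci form $\rho$, such that $d(JV)^\flat=-\rho$. The form $\alpha=dV^\flat$ is basic of type $(1,1)$, and
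\begin{equation}\label{e:system}
2\rho\wedge\omega=u\,\omega^2,\qquad \alpha\wedge\omega=0,\qquad dd^cu\wedge\omega=\rho^2+\alpha^2,\qquad u>0.
\end{equation}
Here $2u$ is the transverse scalar curvature.

We call a compact K\"ahler orbifold surface $(B,\omega)$ with a closed $(1,1)$-form $\alpha$ satisfying \eqref{e:system} a \emph{solution}. Conversely, consider a principal $T^2$-orbibundle over a solution whose real Euler classes span the same subspace as $[\rho],[\alpha]$. If its total space is smooth, then it is a quasiregular non-K\"ahler BHE threefold. When $\alpha=0$ this applies to $X\times S^1$, for $X$ a circle orbibundle whose Euler class is a nonzero multiple of $[\rho]$.

The next lemma is essentially \cite[Theorem 2.4, Lemma 4.6]{Streets}.

\begin{lemma}\label{l:split}
Either a finite cover of $M$ is diffeomorphic to $S^3\times T^3$, or one is diffeomorphic to $X\times T^{2-s}$, where $X^{4+s}$ is compact and simply connected, and either
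\begin{enumerate}
\item $s=2$ and $X$ is the universal cover of $M$, or
\item $s=1$, the universal cover is isometric to $X\times\R$, $V$ is tangent to $\R$, and $\alpha=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The soliton equation reads $\mathrm{Rc}+\nabla^2f=\frac14H^2\geq0$. By \cite[Theorem 6.6]{WW}, the universal cover is isometric to $X\times\R^k$ with $X$ compact and $f$ constant along $\R^k$, and a finite cover of $M$ is diffeomorphic to $X\times T^k$. A parallel field $Z$ tangent to $\R^k$ satisfies $i_ZH=0$ by the soliton equation, so it is Bismut-parallel.

If some such $Z$ is not in the span of $V,JV$, then the Bismut holonomy lies in $SU(3)$ and fixes a complex two-plane, so it is trivial. By \cite{WYZ} the universal cover is then $SU(2)\times\R^3$. Otherwise $Z=aV+bJV$ with $a,b$ constant, and $0=dZ^\flat=a\alpha-b\rho$. Wedging with $\omega$ gives $b=0$. Hence $k\leq1$, and $\alpha=0$ if $k=1$.
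\end{proof}

\begin{lemma}\label{l:bundle}
Let $B$ be a solution with $\pi_1^{\mathrm{orb}}(B)=1$, whose local groups act faithfully on the canonical bundle. Set $s=1$ if $\alpha=0$. Otherwise assume $b_2(B)=2$ and set $s=2$. Then there is a smooth simply connected principal $T^s$-orbibundle $X\to B$ such that $X\times T^{2-s}$ is BHE.
\end{lemma}

\begin{proof}
The integral classes in the span of $[\rho],[\alpha]$ form a saturated lattice of rank $s$ in the free group $H^2_{\mathrm{orb}}(B;\Z)$. Take a basis of it as Euler classes. The map $\pi_2^{\mathrm{orb}}(B)\to\pi_1(T^s)$ is then onto, so $X$ is simply connected. The canonical bundle is associated to $X$, so the local groups act freely on the fibers and $X$ is smooth.
\end{proof}

\section{Diffeomorphism classification}

\subsection{The torsion formula}

Let $X^{4+s}$ be closed and simply connected, with an effective locally free $T^s$-action whose quotient $B$ is a complex orbifold. Every slice representation is a sum of two characters whose kernels meet trivially (cf.\ \cite[Lemma 4.8]{Streets}). So at most two branches of orbifold divisors pass through a point. Two such branches have different generic stabilizers in $T^s$, and therefore belong to different divisors. Thus each $D_i$ is an embedded closed surface, and $\mathcal G$ is defined as in the introduction.

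\begin{prop}\label{p:torsion}
One has $H_2(X)\cong\Z^{b_2(B)-s}\oplus\bigoplus_i(\Z/m_i)^{2g_i}\oplus Z(\mathcal G)$.
\end{prop}

\begin{proof}
As in \cite{Streets} we use the Borel construction $q:\bar B=X\times_{T^s}ET^s\to B$. Both $\bar B$ and $B$ are simply connected. The homotopy sequence of $X\to\bar B\to BT^s$ gives $H_2(\bar B)\cong H_2(X)\oplus\Z^s$. Since $q$ is a rational homology equivalence, it remains to compute $\Tor H_2(\bar B)$. We take cohomology with coefficients in $A=\Q/\Z$. Then $H^2(\bar B)=\mathrm{Hom}(H_2(\bar B),A)$ is the sum of a divisible group and a copy of $\Tor H_2(\bar B)$.

Choose a nonempty finite set $P\subset B$ containing the isolated orbifold points and the points of the $D_i$ where the stabilizer jumps. A superscript $\circ$ denotes removal of $P$, and a bar denotes preimage under $q$. Put $U=B^\circ\setminus\bigcup D_i$, so that $\bar U\simeq U$. The orbits over $P$ have codimension four, so $H^2(\bar B)=H^2(\bar B^\circ)$. The Thom isomorphism gives exact sequences
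\begin{gather*}
H^2(B^\circ)\longrightarrow H^2(U)\xrightarrow{\ \res\ }\bigoplus H^1(D_i^\circ)\xrightarrow{\ \partial\ }H^3(B^\circ),\\
\bigoplus H^0(\bar D_i^\circ)\longrightarrow H^2(\bar B^\circ)\xrightarrow{\ j\ }H^2(U)\xrightarrow{\ \bar\res\ }\bigoplus H^1(\bar D_i^\circ).
\end{gather*}
On a normal disc to $D_i$ the quotient map is $z\mapsto z^{m_i}$, so $\bar\res_i=m_i\,q^*\res_i$. The map $q^*$ is injective on $H^1$ because $q$ has connected fibers. Consequently $\res\circ j$ maps $H^2(\bar B^\circ)$ onto the finite group
\[
K=\{(c_i)\in\ker\partial\ :\ m_ic_i=0\text{ for all }i\},
\]
and its kernel is the sum of the images of $\bigoplus H^0(\bar D_i^\circ)$ and $H^2(B^\circ)$. The first of these groups is divisible. So is the second, because $H_2(B^\circ;\Z)\cong H^2(B,P;\Z)\cong H^2(B;\Z)$ is free. Therefore $K\cong\Tor H_2(\bar B)$.

By duality,
\[
H^1(D_i^\circ)\cong H_1(D_i,D_i\cap P;A)\cong H_1(D_i;A)\oplus\tilde H_0(D_i\cap P;A),
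\]
while $H^3(B^\circ)\cong H_1(B,P;A)\subset H_0(P;A)$, and $\partial$ becomes the boundary map. An element of $K$ thus consists of classes in $H_1(D_i;A)$ killed by $m_i$, together with elements $a_{i,x}\in A$ for $x\in D_i\cap P$ satisfying
\[
m_ia_{i,x}=0,\qquad\sum_xa_{i,x}=0,\qquad\sum_ia_{i,x}=0.
\]
The last condition says that $a_{i,x}=0$ unless $x$ lies on a second divisor $D_j$, in which case $a_{j,x}=-a_{i,x}$. So the $a_{i,x}$ are exactly an element of $Z(\mathcal G)$.
\end{proof}

The elements of $Z(\mathcal G)$ killed by $p$ form $H_1(\mathcal G_p;\Z/p)$. Hence $Z(\mathcal G)=0$ if and only if every $\mathcal G_p$ is a forest. When $s=1$ the stabilizers are cyclic, so all weights equal one and $Z(\mathcal G)=0$.

\subsection{Divisors of positive genus}

Let $B$ be a compact K\"ahler orbifold surface with $b_1=0$ and positive scalar curvature, and let $\pi:Y\to B$ be the minimal resolution of the underlying surface. With $c_i=1-1/m_i\geq\frac12$, minimality gives
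\[
L:=\pi^*c_1^{\mathrm{orb}}(B)=-K_Y-\Delta_Y,\qquad \Delta_Y\geq\sum c_i\tilde D_i,
\]
where $\tilde D_i$ is the strict transform. Since $L\cdot\pi^*[\omega]>0$, also $K_Y\cdot\pi^*[\omega]<0$. So all plurigenera of $Y$ vanish, and $Y$ is rational.

\begin{prop}\label{p:genus}
If $B$ is a solution with $b_1=0$, then at most one $g_i$ is positive, and $(m_i-2)(g_i-1)\leq3$.
\end{prop}

\begin{proof}
Integrating \eqref{e:system} gives $\int\rho^2=-\int\alpha^2\geq0$, as $\alpha$ is anti-self-dual. By the Hodge index theorem $L$ is a nonzero element of the closed positive cone. So $L$ pairs nonnegatively with nef classes, and positively with nef classes of positive square. The same integral identity rules out $b_2(B)=1$, so there is a birational morphism from $Y$ to a Hirzebruch surface $\mathbb F_e$.

Let $a_i,b_i$ be the degrees of the image of $\tilde D_i$ on a fiber and on a section of square $e$. Pairing $L$ with these two nef classes gives
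\begin{equation}\label{e:degrees}
\sum c_ia_i\leq2,\qquad\sum c_ib_i<e+2,
\end{equation}
where for $e=0$ we exchange the rulings if necessary to make the second inequality strict. A curve with $g_i>0$ is not contracted, and satisfies
\[
a_i\geq2,\qquad b_i\geq ea_i,\qquad g_i\leq(a_i-1)\left(b_i-1-\tfrac12ea_i\right).
\]
If there were two such curves, both would have $c_i=\frac12$, $a_i=2$ and $b_i\geq e+2$, contradicting \eqref{e:degrees}.

Now consider one such curve with $m\geq3$, and drop the index. If $a\geq3$, then $a=m=3$ and $3e\leq b<\frac32(e+2)$. So either $e=0$, $b\leq2$ or $e=1$, $b\leq4$, and $g\leq3$. If $a=2$, then $e\leq b-g-1$ and $e\leq b/2$. Substituting each of these in $(1-1/m)b<e+2$ gives $g-1<b/m<4/(m-2)$.
\end{proof}

\subsection{Additional symmetry}

Let $X$ be as in Lemma \ref{l:split}. Let $\mathfrak v$ be spanned by $V,JV$ if $s=2$ and by $JV$ if $s=1$. Let $G$ be the compact group of isometries of $X$ preserving these fields and the transverse K\"ahler structure, and let $T\subset G$ be a maximal torus. Since $\mathfrak v$ is central, $\mathfrak v\subset\mathfrak t$.

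\begin{prop}\label{p:irregular}
If $\dim T>s$, then $X$ admits a locally free $T^s$-action with complex orbifold quotient, and $H_2(X)$ is torsion-free.
\end{prop}

\begin{proof}
We first perturb $\mathfrak v$, as is customary for Reeb fields in Sasakian geometry. For $\xi\in\mathfrak t$ write $i_\xi\omega=-dh_\xi$ with $h_\xi$ of mean zero. This defines a $T$-invariant map $h:X\to\mathfrak t^*$ which annihilates $\mathfrak v$. Choose an $s$-dimensional subtorus $T'$ with $\mathfrak t'$ close to $\mathfrak v$. Its orbits are transverse to the invariant CR structure $\mathcal H$, so $B=X/T'$ is a complex orbifold. Let $\eta'$ be the $\mathfrak t'$-valued connection form with kernel $\mathcal H$. The form $\omega-d\IP{h,\eta'}$ is closed and $T'$-basic. It has type $(1,1)$, because on $\mathcal H$ the components of $d\eta'$ are pointwise combinations of $\rho$ and $\alpha$. It converges smoothly to $\omega$ as $\mathfrak t'\to\mathfrak v$. So we may assume that $B$ is K\"ahler with positive scalar curvature, and hence rational.

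The torus $T/T'$ acts nontrivially on $B$. A circle in it extends to a $\C^*$-action preserving each $D_i$. By \cite{OW} there is an equivariant resolution $Y\to B$ and an invariant morphism $\phi:Y\to\PP^1$ with connected fibers, having two disjoint sections of fixed points, such that every fiber is a chain of smooth rational curves joining the two sections. Each invariant irreducible curve is one of these sections or a component of a fiber. Hence every $g_i$ vanishes.

Suppose $\mathcal G_p$ contains a cycle, and let $Z$ be the union of the corresponding divisors. The preimage of $Z$ in $Y$ is an invariant curve with $b_1>0$. It must therefore contain both sections and two complete fibers, say $\phi^{-1}(0)$ and $\phi^{-1}(\infty)$. As a rational function on $B$, $\phi$ then has zeros and poles only along $Z$. In every uniformizing chart its divisor is thus divisible by $p$, and its local $p$th roots define an orbifold covering of $B$. Since $\pi_1^{\mathrm{orb}}(B)=1$, we conclude that $\phi$ is a $p$th power. This is impossible, because its general fiber is connected. Proposition \ref{p:torsion} now finishes the proof.
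\end{proof}

\subsection{Main proofs}

\begin{proof}[Proof of Theorem \ref{t:infinite}]
By Lemma \ref{l:split} we may assume $s=1$. The group $H^2(X;\Z)$ is torsion-free and $\rho$ is exact on $X$, so $c_1(\mathcal H)=0$ and $X$ is spin. As $X$ is a soliton with $H\neq0$, we have $b_2(X)=b_3(X)\geq1$ by \cite[Proposition 2.1]{Streets}. By Smale's theorem \cite{Smale}, $X$ is determined by $H_2(X)$.

If $\dim T>1$, Proposition \ref{p:irregular} gives $X\cong N_r$. If $\dim T=1$, then $X/T$ is a solution, and Propositions \ref{p:torsion} and \ref{p:genus} give $X\cong N_r\#^nL_m$ with the stated bound. In this last case $T$ is the identity component of $G$, so a finite index subgroup of the deck group lies in $T\times\R$. Hence $V,JV$ generate a compact two-torus, and $M$ is quasiregular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:finite}]
Here $X=M$, and $\dim T>2$ if $M$ is not quasiregular. By Propositions \ref{p:torsion}, \ref{p:genus} and \ref{p:irregular}, it suffices to show that $M\cong M_r$ if $H_2(M)$ is torsion-free and $M$ has a locally free $T^2$-action with complex orbifold quotient $B$. For this we follow \cite{Streets}.

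By duality all homology of $M$ is torsion-free. Also $c_1(M)=0$, so $M$ is spin. The Euler classes are nonzero and pull back to zero, so Poincar\'e duality on $B$ shows that $H^4(B;\R)\to H^4(M;\R)$ vanishes. The map $H^2(B;\R)\to H^2(M;\R)$ is onto, and $p_1(M)$ is pulled back from $B$. Hence the cubic form and $p_1$ vanish. Finally $\chi(M)=0$ gives $b_3=2b_2+2$. By Wall's classification \cite{Wall}, $M\cong M_{b_2+1}$.
\end{proof}

\section{A gluing theorem}

Let $(B_0,\omega_0,\alpha_0)$ be a solution with $b_1=0$, and let $T$ now denote a maximal torus of holomorphic isometries of $B_0$. We consider two ways of modifying $B_0$ at a finite set $P$.

\smallskip\noindent\textbf{(R) Partial resolution.} At each $p\in P$ the local group $\Gamma_p$ is abelian, and we are given a nontrivial cyclic subgroup $G_p\subset\Gamma_p\cap SU(2)$. Then $T$ fixes $p$, and $T$ and $\Gamma_p$ act diagonally in suitable normal coordinates $z$. Let $Y_p$ be the minimal resolution of $\C^2/G_p$. We obtain an orbifold $B_\eps=\hat B$ by replacing $\C^2/\Gamma_p$ with $Y_p/(\Gamma_p/G_p)$. The action of $T$ lifts, and the canonical bundle of $\hat B$ is the pullback of that of $B_0$.

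\smallskip\noindent\textbf{(S) Smoothing.} Here $B_0=\Sigma_1\times\Sigma_2$, where each $\Sigma_j$ is an orbifold sphere with at least three cone points, and the curvatures are $1$ and $\kappa\in\{0,1\}$. We take $\omega_0=\omega_1+\omega_2$ and $\alpha_0=\kappa(\omega_1-\omega_2)$, and $T$ is trivial. Choose affine coordinates in which $\infty$ is not a cone point. Let $f_j$ be nonconstant polynomials on $\Sigma_j$ whose zeros are simple and are cone points of a common order $m$. Put $P=\{f_1=f_2=0\}$. We obtain $B_\eps$ by replacing the orbifold curve $\{f_1f_2=0\}$ in $\PP^1\times\PP^1$ with the closure of $\{f_1f_2=\eps^{2m}\}$, again with multiplicity $m$. For small $\eps$ this curve is smooth, transverse to the remaining orbifold lines, and avoids their crossing points.

\smallskip
In both cases $H^2(B_0;\R)$ embeds in $H^2(B_\eps;\R)$, preserving products and $c_1^{\mathrm{orb}}$.

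\begin{thm}\label{t:gluing}
In either case, for small $\eps>0$ the orbifold $B_\eps$ carries a solution $(\omega,\alpha)$ with $[\alpha]=[\alpha_0]$.
\end{thm}

\subsection{The linearized equation}

The following positivity is a form of the moment map picture of \cite{ALL}. We include a direct proof. Subscripts denote covariant derivatives in a unitary frame, and $\Box\varphi=\varphi_{j\bar j}$.

\begin{lemma}\label{l:positive}
Vary a solution by $\dot\omega=i\partial\bar\partial\varphi$ and $\dot\alpha=i\partial\bar\partial\psi$, preserving the first two equations of \eqref{e:system} to first order. Let $E=dd^cu\wedge\omega-\rho^2-\alpha^2$. Then
\[
\int\varphi\,\dot E=\int\left(|\varphi_{jk\bar k}|^2+u|\varphi_{jk}|^2+|\alpha_{j\bar k}\varphi_k-\psi_j|^2\right)\omega^2.
\]
\end{lemma}

\begin{proof}
Put $\Theta=i\partial\bar\partial\varphi$ and $F=\Box\varphi$. Then $\dot\rho=-i\partial\bar\partial F$, $\dot u=-\Box F-\IP{\rho,\Theta}$ and $\Box\psi=\IP{\alpha,\Theta}$. For $(1,1)$-forms, $2a\wedge b=(\operatorname{tr}a\operatorname{tr}b-\IP{a,b})\omega^2$. Integrating by parts, and omitting the volume form $\omega^2$ from now on, we find
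\[
\int\varphi\,\dot E=\int|\partial F|^2-2F\IP{\rho,\Theta}+u(2F^2-|\Theta|^2)-|\partial\psi|^2.
\]
Let $I=F\operatorname{Re}(u_{\bar k}\varphi_k)$. The identities $\varphi_{jk\bar k}=F_j+\rho_{j\bar k}\varphi_k$ and $\rho_{j\bar k,\bar j}=u_{\bar k}$ give
\begin{align*}
\int|\varphi_{jk\bar k}|^2&=\int|\partial F|^2-2F\IP{\rho,\Theta}-2I+|\rho_{j\bar k}\varphi_k|^2,\\
\int u|\varphi_{jk}|^2&=\int u(2F^2-|\Theta|^2)+2I+(\Box u)|\partial\varphi|^2-u\,\rho_{j\bar k}\varphi_k\varphi_{\bar j}.
\end{align*}
The equation $E=0$ says $\Box u=\det\rho+\det\alpha$. Applying the Cayley-Hamilton theorem to $\rho$ and to the trace-free $\alpha$,
\[
|\rho_{j\bar k}\varphi_k|^2-u\,\rho_{j\bar k}\varphi_k\varphi_{\bar j}+(\Box u)|\partial\varphi|^2=\det\alpha\,|\partial\varphi|^2=-|\alpha_{j\bar k}\varphi_k|^2.
\]
Finally $\alpha$ is coclosed, so $\int|\alpha_{j\bar k}\varphi_k-\psi_j|^2=\int|\alpha_{j\bar k}\varphi_k|^2-|\partial\psi|^2$. Adding these identities proves the lemma.
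\end{proof}

\subsection{Approximate solutions}

Let $\lambda$ be a weight function on $B_\eps$, comparable to $\eps+|z|$ near $P$ and to $1$ elsewhere. A tensor is $O(\eps^a\lambda^b)$ if its $k$th derivatives are bounded by $C_k\eps^a\lambda^{b-k}$, uniformly in $\eps$. All objects below are $T$-invariant.

\begin{lemma}\label{l:approx}
There are a K\"ahler form $\omega_\eps$ with Ricci form $\rho_\eps$, a closed $(1,1)$-form $\alpha_\eps\in[\alpha_0]$, and a function $u_\eps\geq\min u_0$ on $B_\eps$, with the following properties.
\begin{enumerate}
\item Near $p$, $B_\eps$ is an open subset of a finite quotient of a fixed Ricci-flat ALE K\"ahler manifold $Y_p$ scaled by $\eps$, and $\omega_\eps$ differs from the ALE form by $O(\lambda^2)$.
\item $\rho_\eps$, $\alpha_\eps$, $u_\eps$ and $dd^cu_\eps$ are $O(1)$.
\item The region $\{\lambda\geq C\eps\}$ is identified with a region of $B_0$, where these four tensors, $\omega_\eps$, and the complex structure differ from their counterparts by $O(\eps^4\lambda^{-4})$.
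\end{enumerate}
\end{lemma}

\begin{proof}
We first construct the local models. In both cases we claim that (3) holds for the complex structure, and that where $|z|\geq C\eps$ the scaled ALE form is $dd^c\Phi_\eps$, with
\begin{equation}\label{e:potential}
\Phi_\eps=\tfrac14|z|^2+O(\eps^4\lambda^{-2}).
\end{equation}
In case (R) the identification is holomorphic. The metric is provided by \cite[Theorem 8.2.3]{Joyce}, and it is invariant under the diagonal torus by uniqueness.

In case (S), choose constants $c_j>0$ so that $x_j=c_jf_j$ and $z_j=x_j^{1/m}$ satisfy $\omega_0=dd^c(\frac14|z|^2+O(|z|^4))$ near $p$. There $B_\eps$ is the quotient of
\[
\{x_1x_2=\zeta^m+\tau\},\qquad\tau=c_1c_2\eps^{2m},
\]
by $\Z/m$ acting on $\zeta$. Let $\zeta_j=\mu e^{2\pi ij/m}$, where $\mu^m=-\tau$. The Gibbons-Hawking metric with centers $\zeta_j$ \cite{GH,Hitchin} is Ricci-flat, ALE and $\Z/m$-invariant. The Legendre transform \cite{HKLR} gives its K\"ahler potential as
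\[
\Phi_\eps=\frac1{2m}\sum_j\ell_j,\qquad \ell_j=\left(\sigma^2+|\zeta-\zeta_j|^2\right)^{1/2},
\]
where $\sigma$ is determined by $\prod(\ell_j+\sigma)-\prod(\ell_j-\sigma)=|x_1|^2-|x_2|^2$. At $\tau=0$ this potential is $\frac14|z|^2$.

Put $t=\eps^{2m}$. Away from $P\times\{0\}$, the total space of the family of orbifolds submerses onto the $t$-line. Choose a lift of $\partial_t$ which near $P$ is homogeneous for the scaling $(x_j,\zeta,t)\mapsto(c^mx_j,c^2\zeta,c^{2m}t)$. Its flow embeds $\{|z|\geq C\eps\}\subset B_0$ in $B_\eps$. By homogeneity, the complex structure changes by $O(\eps^{2m}\lambda^{-2m})$. On a fixed annulus the potential is smooth in $\mu$, by the implicit function theorem. It is invariant under $\mu\mapsto e^{2\pi i/m}\mu$, so it equals $\frac14|z|^2+O(|\mu|^2)$. Since $|\mu|$ is a constant times $\eps^2$, homogeneity gives \eqref{e:potential}.

We now glue. Near $p$ write $\omega_0=dd^c(\frac14|z|^2+\phi_p)$ and $\alpha_0=dd^c\psi_p$, with $\phi_p=O(|z|^4)$ and $\psi_p=O(|z|^2)$. Also $u_0-u_0(p)=O(|z|^2)$, since $\Gamma_p$ fixes no nonzero covector. Let $\chi$ be a fixed cutoff equal to one near $P$. The forms
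\[
\omega'=\omega_0-dd^c\big(\chi(\tfrac14|z|^2+\phi_p)\big),\qquad\alpha'=\alpha_0-dd^c(\chi\psi_p)
\]
vanish near $P$. In case (R) they are forms on $B_\eps$. In case (S) write each as $\theta+dd^cf$, with $\theta$ a smooth closed $(1,1)$-form on $\PP^1\times\PP^1$ and $f$ an orbifold function. We may take $\theta$ and $f$ to vanish near $P$. Transporting $f$ by the embedding gives closed $(1,1)$-forms on $B_\eps$, changed by $O(\eps^4)$, which we still call $\omega',\alpha'$.

Let $\chi_\eps$ be a cutoff which vanishes for $|z|\leq2C\eps$ and equals one for $|z|\geq3C\eps$. Set
\[
\omega_\eps=\omega'+dd^c\big(\chi(\Phi_\eps+\chi_\eps\phi_p)\big),\quad
\alpha_\eps=\alpha'+dd^c(\chi\chi_\eps\psi_p),\quad
u_\eps=u_0(p)+\chi_\eps(u_0-u_0(p)),
\]
where $dd^c\Phi_\eps$ means the ALE form in the core, and $u_\eps=u_0$ away from $P$. All the estimates except those on $\rho_\eps$ are immediate. Near $p$ we have $\rho_\eps=-\frac12dd^c\log(\omega_\eps^2/(dd^c\Phi_\eps)^2)$. This logarithm is $O(\lambda^2)$, and where $\chi_\eps=1$ it differs from its counterpart on $B_0$ by $O(\lambda^2\cdot\eps^4\lambda^{-4})$. This gives the estimates on $\rho_\eps$, after enlarging $C$.
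\end{proof}

\subsection{Uniform estimates}

Let $\mathfrak h$ be the space spanned by the constants and the Hamiltonians of $T$ on $B_0$, with basis $h_0=1,h_1,\dots,h_d$. Fix invariant four-forms $\nu_b$ supported away from $P$ with $\int h_a\nu_b=\delta_{ab}$. For a quadruple $v=(\varphi,F,\psi,w)$ of invariant functions on $B_\eps$, put
\[
\omega=\omega_\eps+dd^c\varphi,\quad\rho=\rho_\eps-\tfrac12dd^cF,\quad\alpha=\alpha_\eps+dd^c\psi,\quad u=u_\eps+w,
\]
and define
\[
\mathcal E(v)=\begin{pmatrix}
\omega^2-e^F\omega_\eps^2\\
2\rho\wedge\omega-u\,\omega^2\\
\alpha\wedge\omega+(\int\psi\nu_0)\nu_0\\
dd^cu\wedge\omega-\rho^2-\alpha^2+\sum_b(\int\varphi\nu_b)\nu_b
\end{pmatrix}.
\]
Vanishing of the first entry makes $\rho$ the Ricci form of $\omega$. Up to the two finite rank terms, the derivative $\mathcal L$ of $\mathcal E$ at $0$ is
\[
\mathcal Lv=\begin{pmatrix}
2dd^c\varphi\wedge\omega_\eps-F\omega_\eps^2\\
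-dd^cF\wedge\omega_\eps+2(\rho_\eps-u_\eps\omega_\eps)\wedge dd^c\varphi-w\,\omega_\eps^2\\
dd^c\psi\wedge\omega_\eps+\alpha_\eps\wedge dd^c\varphi\\
dd^cw\wedge\omega_\eps+dd^cu_\eps\wedge dd^c\varphi+\rho_\eps\wedge dd^cF-2\alpha_\eps\wedge dd^c\psi
\end{pmatrix}.
\]
Its symbol is triangular with Laplacians on the diagonal. So $\mathcal L$ is elliptic of index zero.

Let $\|f\|_{k,\delta}$ be the supremum of $\lambda^{-\delta}$ times the scale-invariant $C^{k,1/2}$ norm of $f$ on balls of radius comparable to $\lambda$, in uniformizing charts. We give the unknowns three different weights:
\[
\|v\|=\|\varphi\|_{2,-1/4}+\|F\|_{2,-1/2}+\|\psi\|_{2,-1/2}+\|w\|_{2,-3/4}.
\]
The four entries of $\mathcal E$ are measured in $\|\cdot\|_{0,\delta}$ with $\delta=-\frac94,-\frac52,-\frac52,-\frac{11}4$ respectively.

\begin{lemma}\label{l:inverse}
For small $\eps$, $\mathcal L$ is invertible and $\|\mathcal L^{-1}\|$ is bounded independently of $\eps$.
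\end{lemma}

\begin{proof}
Fix $\delta\in(-2,0)$. By \cite[Theorem 8.3.5]{Joyce} and the maximum principle, $Y_p$ carries a positive function $b=O(\lambda^\delta)$ with $\Delta b=-\lambda^{\delta-2}$. By Lemma \ref{l:approx}(1), its rescaling satisfies $\Delta_{\omega_\eps}b\leq-\frac12\lambda^{\delta-2}$ on $\{\lambda\leq\lambda_1\}$ for a fixed small $\lambda_1$. The maximum principle and Schauder estimates then give, uniformly in $\eps$,
\[
\|f\|_{2,\delta}\leq C\Big(\|\Delta_{\omega_\eps} f\|_{0,\delta-2}+\sup_{\lambda\geq\lambda_1}|f|\Big).
\]
Apply this to each entry of $v$. By Lemma \ref{l:approx}(2) and the choice of weights, the off-diagonal terms of $\mathcal L$ have norm at most $C\lambda_2^{1/4}\|v\|$ on $\{\lambda\leq\lambda_2\}$. For a fixed small $\lambda_2$ they can be absorbed. Using interior estimates on the rest of $B_\eps$, we obtain a fixed $\lambda_3>0$ such that
\[
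\|v\|\leq C\Big(\|\mathcal Lv\|+\sup_{\lambda\geq\lambda_3}|v|\Big).
\]

If the lemma fails, there are $\eps_i\to0$ and $v_i$ with $\|v_i\|=1$ and $\|\mathcal Lv_i\|\to0$. A subsequence converges in $C^2_{\mathrm{loc}}(B_0\setminus P)$ to a nonzero $v$ annihilated by the corresponding operator of $B_0$. Its $k$th derivatives are bounded by $C|z|^{-3/4-k}$ for $k\leq2$. So $v\in W^{2,q}$ across $P$ for $1<q<16/11$, and $v$ is smooth by elliptic regularity.

Integrating the third equation gives $\int\psi\nu_0=0$. The first three equations then say that $v$ is a variation as in Lemma \ref{l:positive}, up to a factor of two in $\varphi$ and $\psi$. Pairing the fourth equation with $\varphi$ yields $\varphi_{jk}=0$ and $\int\varphi\nu_b=0$ for all $b$. So $\varphi$ is an invariant Killing potential. It lies in $\mathfrak h$ by maximality of $T$, and hence vanishes. Then $F$, $w$ and $\psi$ vanish too, a contradiction.
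\end{proof}

\subsection{Main proof}

\begin{proof}[Proof of Theorem \ref{t:gluing}]
By Lemma \ref{l:approx}, the first entry of $\mathcal E(0)$ vanishes and the others are $O(\eps^4\lambda^{-4})$. Hence $\|\mathcal E(0)\|\leq C\eps^{5/2}$. The remainder $\mathcal N(v)=\mathcal E(v)-\mathcal E(0)-\mathcal Lv$ is
\[
\mathcal N(v)=\begin{pmatrix}
(dd^c\varphi)^2-(e^F-1-F)\omega_\eps^2\\
-dd^c\varphi\wedge(dd^cF+u\,dd^c\varphi+2w\,\omega_\eps)\\
dd^c\varphi\wedge dd^c\psi\\
dd^c\varphi\wedge dd^cw-\frac14(dd^cF)^2-(dd^c\psi)^2
\end{pmatrix}.
\]
We have $\|dd^c\varphi\|_{0,0}\leq C\eps^{-9/4}\|v\|$ and $\lambda^{-5}\leq C\eps^{-9/4}\lambda^{-11/4}$. So for $\|v\|,\|v'\|\leq\eps^{9/4}$,
\[
\|\mathcal N(v)-\mathcal N(v')\|\leq C\eps^{-9/4}(\|v\|+\|v'\|)\|v-v'\|.
\]
By Lemma \ref{l:inverse}, the map $v\mapsto-\mathcal L^{-1}(\mathcal E(0)+\mathcal N(v))$ is a contraction of a ball of radius $C'\eps^{5/2}$. Its fixed point has $|dd^c\varphi|\leq C\eps^{1/4}$ and $|w|\leq C\eps^{7/4}$, so $\omega>0$ and $u>0$. It is smooth, by elliptic regularity applied to the four equations in turn.

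It remains to remove the finite rank terms. Since $[\alpha]\cdot[\omega]=[\alpha_0]\cdot[\omega_0]=0$, the third equation gives $\alpha\wedge\omega=0$. The fourth reads $E=\sum c_b\nu_b$ for constants $c_b$, with $E$ as in Lemma \ref{l:positive}. We claim that $\int hE=0$ whenever $i_\xi\omega=-dh$ for some $\xi\in\mathfrak t$. Suitably normalized, these Hamiltonians converge to those of $\omega_0$ on the supports of the $\nu_b$. So the claim forces all $c_b=0$, and proves the theorem.

For constant $h$ the claim is the identity $[\rho]^2+[\alpha]^2=0$, which is inherited from $B_0$. This settles case (S). In case (R), we compute the Futaki invariant of \cite{ALL} in equivariant cohomology. Put $h_\rho=-\Box h$, so that $i_\xi\rho=-dh_\rho$, and choose $h_\alpha$ with $i_\xi\alpha=-dh_\alpha$. Integrating by parts gives
\[
\int hE=-\int(\omega+h)\wedge\big((\rho+h_\rho)^2+(\alpha+h_\alpha)^2\big).
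\]
The right side depends only on the classes of $\omega+h$, $\rho+h_\rho$ and $\alpha+h_\alpha$ for the differential $d+i_\xi$. The last two are pulled back from $B_0$, because the resolution is crepant and $[\alpha]=[\alpha_0]$. So they have representatives, pulled back from $B_0$, which are constant functions near the exceptional set. The first has a representative which agrees with $\omega_0$ and its Hamiltonian outside a smaller neighborhood of that set. With these choices the integrand has no component of degree four near the exceptional set. The integral therefore equals the corresponding integral over $B_0$, which vanishes because $B_0$ is a solution.
\end{proof}

\section{Examples}

\subsection{Quotients of \texorpdfstring{$S^3\times S^3$}{S3 x S3}}\label{s:quotients}

Let $\Gamma\subset\{(\gamma_1,\gamma_2)\in U(2)\times U(2):\det\gamma_1\det\gamma_2=1\}$ be a finite group generated by elements which have fixed points on $S^3\times S^3$. Then $(S^3\times S^3)/\Gamma$ is a principal $T^2$-orbibundle over $B_0=(\PP^1\times\PP^1)/\Gamma$. The base is a solution with $\rho_0=\omega_0=\omega_1+\omega_2$ and $\alpha_0=\omega_1-\omega_2$, and the Euler classes span the same plane as $[\rho_0],[\alpha_0]$.

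The stabilizer in $\Gamma$ of a point of $S^3\times S^3$ acts faithfully on the normal space to the $T^2$-orbit, by $\diag(\det\gamma_1,\det\gamma_2)\in SU(2)$. So the nontrivial stabilizers give data $P,G_p$ as in (R). Let $X_\Gamma$ be the pullback of the bundle to $\hat B$. It is smooth, because $\Gamma_p/G_p$ acts freely on the fiber. It is simply connected by van Kampen's theorem, because the $Y_p$ are simply connected and the stabilizers generate $\Gamma$. By Theorem \ref{t:gluing} it is BHE, and
\[
b_2(X_\Gamma)=b_2(\hat B)-2=\sum_{p\in P}(|G_p|-1).
\]

\subsection{The standard manifolds}

\begin{proof}[Proof of Theorem \ref{t:standard}]
The cases $S^3\times T^3$, $M_1$ and $N_1\times S^1$ are known \cite{ALL}, so let $r\geq2$. Let $\Gamma$ be generated by $(\diag(1,e^{2\pi i/r}),\diag(1,e^{-2\pi i/r}))$. Its nontrivial elements all fix the same single $T^2$-orbit, and $\hat B$ has no orbifold divisors. So $b_2(X_\Gamma)=r-1$, and $X_\Gamma\cong M_r$ by Theorem \ref{t:finite}.

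For $N_r\times S^1$ we start from the orthotoric solutions of \cite{CGMS,ALL}. Given $0<\mu<1<\nu$, let $A_1=\mu^2x^2-(1-x)^2$ and $A_2=(1-y)^2-\nu^2y^2$. On the rectangle where both are positive we have $x>y$, and
\[
g=(x-y)\Big(\frac{dx^2}{A_1}+\frac{dy^2}{A_2}\Big)+\frac{A_1(dt_1+y\,dt_2)^2+A_2(dt_1+x\,dt_2)^2}{x-y}
\]
is K\"ahler, with $\omega=d(x+y)\wedge dt_1+d(xy)\wedge dt_2$. Putting $c=\nu^2-\mu^2$, one computes
\[
\rho=c\,d\Big(\frac{y\,dt_1+xy\,dt_2}{x-y}\Big),\qquad u=\frac c{x-y},\qquad dd^cu\wedge\omega=\rho^2=-\frac{c^2xy}{(x-y)^4}\,\omega^2.
\]
So \eqref{e:system} holds with $\alpha=0$. The image of the moment map $(x+y,xy)$ is a convex quadrilateral. By the toric boundary conditions \cite{ACGT}, for any lattice $\Lambda$ containing the vectors
\[
n(\sigma)=\frac1\sigma\Big(\frac1{1+\sigma},-1\Big),\qquad\sigma=-\nu,\,-\mu,\,\nu,\,\mu,
\]
the metric extends to the toric orbifold $B_0$ with lattice $\Lambda$ and these labelled normals. Call them $n_1,\dots,n_4$, in this cyclic order. They satisfy the affine relation
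\[
(1-\nu)n_1+(1+\nu)n_3=(1-\mu)n_2+(1+\mu)n_4.
\]

Choose $\mu=\frac{r-1}{r+1}$ and $\nu=\frac{3r-1}{r+1}$. Then the same relation is satisfied by
\[
w_1=(0,0),\quad w_2=(r,0),\quad w_3=(1,1),\quad w_4=(1,2).
\]
So after a rational linear change of coordinates, $n_i=w_i-w_0$ for some $w_0\in\Q^2$. Take $\Lambda=\Z^2+\Z w_0$, the image of $\Z^3$ under $(a,w)\mapsto w-aw_0$. The element $(n_2-n_1)/r\in\Lambda$ generates a subgroup $\Z/r\subset SU(2)$ of the local group at the vertex between the first two edges. Resolve it as in (R). This inserts the normals $(j,0)-w_0$ for $0<j<r$, so $b_2(\hat B)=r+1$. By Theorem \ref{t:gluing}, $\hat B$ is a solution. It has $\alpha=0$, since $\alpha$ is harmonic and exact.

Let $X$ be the five-dimensional $T^3$-space over the moment polygon of $\hat B$ whose edges have isotropy vectors $(1,w)$, for
\[
w=(0,0),(1,0),\dots,(r,0),(1,1),(1,2).
\]
Cyclically consecutive $w$ differ by primitive vectors, so $X$ is smooth. The isotropy vectors generate $\Z^3$, so $X$ is simply connected. The circle generated by $(1,w_0)$ acts locally freely with quotient $\hat B$. Since all isotropy vectors have first coordinate $1$, the class $c_1^{\mathrm{orb}}(\hat B)$ is a multiple of the Euler class. Hence $X\times S^1$ is BHE. The orbifold divisors are toric, so $H_2(X)=\Z^r$ by Proposition \ref{p:torsion}. As in the proof of Theorem \ref{t:infinite}, $X$ is spin, and $X\cong N_r$.
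\end{proof}

\subsection{Examples with torsion}

We use the following consequence of Nori's theorem \cite{Nori}. If $C\subset\PP^1\times\PP^1$ is a smooth curve of bidegree $(a,b)$ with $a,b>0$, then the fundamental group of its complement is abelian. It is therefore cyclic of order $\gcd(a,b)$, generated by a meridian.

\begin{proof}[Proof of Theorem \ref{t:torsion}]
(1) Let $\Sigma$ be a flat elliptic curve. Let the dihedral group of order $2m$ act on $\PP^1$ by rotations, and on $\Sigma$ by $\pm1$ with kernel $\Z/m$. The quotient $B_0$ of $\PP^1\times\Sigma$ is a solution with $\alpha=0$, $b_1=0$ and $b_2=2$. Its orbifold locus consists of eight points $\C^2/\pm1$ and one copy of $\Sigma$, of multiplicity $m$, lying over the image of the poles. Resolve the eight points. By Theorem \ref{t:gluing}, $\hat B$ is a solution with $\alpha=0$ and $b_2=10$.

The group $\pi_1^{\mathrm{orb}}(B_0)$ acts on $\PP^1\times\C$, and is generated by the elements acting on $\C$ as $y\mapsto y_0-y$. These are involutions with isolated fixed points, so the resolution kills them. Thus $\pi_1^{\mathrm{orb}}(\hat B)=1$. The remaining local groups are generated by reflections along $\Sigma$, and act faithfully on the canonical bundle. Lemma \ref{l:bundle} gives a BHE threefold $X\times S^1$, and $H_2(X)=\Z^9\oplus(\Z/m)^2$ by Proposition \ref{p:torsion}. By Smale's theorem, $X\cong N_9\#L_m$.

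For the other example apply (S) to $S^2(2,2,2)\times S^2(2,2,2,2)$, with $f_1,f_2$ vanishing at all cone points. We obtain a solution with $\alpha=0$ on $\PP^1\times\PP^1$, whose orbifold locus is a smooth curve of bidegree $(3,4)$, genus six and multiplicity two. Its orbifold fundamental group is trivial. The same argument gives $X\cong N_1\#^6L_2$.

(2) Apply (S) to $S^2(2,2,m)\times S^2(2,2,m)$, with $f_1,f_2$ linear and vanishing at the points of order $m$. Pull the solution back by the double covers of the two factors branched at the points of order two. This is an orbifold covering. It yields a solution with $\alpha\neq0$ on $\PP^1\times\PP^1$, whose orbifold locus is a smooth curve of bidegree $(2,2)$ and multiplicity $m$. For odd $m$ its orbifold fundamental group is trivial. Lemma \ref{l:bundle} gives a simply connected BHE threefold, and Proposition \ref{p:torsion} gives $H_2=(\Z/m)^2$.

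(3) Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. In \S\ref{s:quotients} take $\Gamma$ generated by
\[
(\sigma_1,\sigma_1),\quad(\sigma_2,\sigma_1),\quad(\sigma_3,\sigma_2),\quad(\sigma_3,\sigma_3).
\]
These are involutions with fixed points, commuting up to signs. Their images form a basis of $(\Z/2)^2\times(\Z/2)^2\subset SO(3)\times SO(3)$. So $B_0=S^2(2,2,2)\times S^2(2,2,2)$, with rational divisors $D_1,D_2,D_3$ and $D_1',D_2',D_3'$ of multiplicity two.

An element of $\Gamma$ lying over the image of $(\sigma_i,\sigma_j)$ has a fixed point on $S^3\times S^3$ exactly when its components have determinant $-1$. This happens exactly when it is a product of an odd number of generators. Of the nine pairs $(i,j)$, only the four listed above have this property. So we resolve exactly four of the points $D_i\cap D_j'$, each with $G_p=\{\pm1\}$, and $b_2(X_\Gamma)=4$.

Each resolution separates $D_i$ from $D_j'$. The residual involution $\diag(1,-1)$ acts nontrivially on the exceptional curve, so no new orbifold divisor appears. The graph $\mathcal G$ therefore consists of the edge $D_3D_1'$ and the four-cycle $D_1D_2'D_2D_3'$, with all weights equal to two. Hence $Z(\mathcal G)=\Z/2$, and $H_2(X_\Gamma)=\Z^4\oplus\Z/2$.
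\end{proof}

\end{document}
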